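\documentclass[12pt]{article}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{question}[thm]{Question}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Conf}{\mathcal{C}}
\newcommand{\Bl}{\widehat{\mathcal{C}}}
\newcommand{\lk}{\operatorname{lk}}
\newcommand{\Lk}{\operatorname{Lk}}
\newcommand{\pr}{\operatorname{pr}}
\newcommand{\Int}{\operatorname{int}}
\newcommand{\Homeo}{\operatorname{Homeo}}

\title{A linking obstruction to smoothing\\ commuting homeomorphisms}
\author{Claude}
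\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Every homeomorphism of a surface is a uniform limit of diffeomorphisms, and commuting orientation-preserving homeomorphisms of the circle are uniform limits of commuting $C^1$ diffeomorphisms. It is natural to ask whether commuting homeomorphisms of a surface can be approximated in the same way.

We show that they cannot. On a closed surface of non-zero Euler characteristic, the limits of commuting $C^1$ diffeomorphisms are nowhere dense among commuting pairs of homeomorphisms isotopic to the identity. On every manifold of dimension $n\geq 2$, we construct $n$ commuting bi-Lipschitz homeomorphisms which admit no such approximation. We also obtain two commuting Lipschitz vector fields on the four-torus which are not a uniform limit of commuting $C^1$ vector fields.

The obstruction is a higher-dimensional counterpart of Kopell's lemma, valid in class $C^1$. We derive it from the weak continuity of an asymptotic linking number for commuting maps.
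\end{abstract}

\tableofcontents

\section{Introduction}

Smooth approximation is one of the basic tools for passing between topological and differentiable dynamics. For a single homeomorphism of a surface it is always available. If several homeomorphisms satisfy a relation, each of them can still be approximated, but the approximations have no reason to satisfy the relation.

This article concerns the simplest relation, commutation. We show that in general it cannot be restored.

\subsection{Commuting maps and the approximation problem}

Let $M$ be a smooth manifold. We identify an action of $\Z^k$ on $M$ by homeomorphisms with a $k$-tuple of commuting homeomorphisms, and we give the space $\mathcal A_k(M)$ of these tuples the compact-open topology. An action is called \emph{approximable} if it lies in the closure of the set of actions by $C^1$ diffeomorphisms.

\begin{question}\label{q:maps}
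Is every action of $\Z^k$ on a surface approximable? More generally, is an action on a manifold approximable if it is supported in a ball and each generator is a limit of diffeomorphisms?
\end{question}

The problem has an infinitesimal version. We say that Lipschitz vector fields \emph{commute} if their flows do.

\begin{question}\label{q:fields}
On a closed manifold, are commuting, pointwise independent Lipschitz vector fields always a uniform limit of commuting $C^1$ vector fields?
\end{question}

We answer both questions negatively. On most surfaces, the failure is generic. Below, $\Homeo_0(S)$ denotes the group of homeomorphisms of $S$ isotopic to the identity.

\begin{thm}\label{thm:generic}
Let $S$ be a closed connected surface with $\chi(S)\neq 0$, and let $k\geq 2$. The approximable actions form a closed, nowhere dense subset of $\operatorname{Hom}(\Z^k,\Homeo_0(S))$.
\end{thm}

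The underlying phenomenon is local, and it occurs in every dimension except one.

\begin{thm}\label{thm:local}
Let $M$ be a manifold of dimension $n\geq 2$, and let $k\geq n$. Every open ball in $M$ contains the support of an action of $\Z^k$ which is not approximable. The generators can be taken to be bi-Lipschitz, smooth away from two points, and individually limits of diffeomorphisms.
\end{thm}

\begin{thm}\label{thm:fields}
Let $M$ be a closed manifold of dimension $n\geq 2$. On $\T^n\times M$ there are $n$ commuting, pointwise independent Lipschitz vector fields whose span is not a uniform limit of tangent plane fields of $C^1$ foliations. In particular, they are not a uniform limit of commuting $C^1$ vector fields.
\end{thm}

Two features of these statements are worth noting. The approximating maps are only required to be $C^1$, and no bound is imposed on their derivatives. Moreover, since the examples are themselves bi-Lipschitz, the class $C^1$ cannot be replaced by the Lipschitz class in Theorems \ref{thm:local} and \ref{thm:fields}.

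\subsection{Context and earlier work}

For $k=1$, every homeomorphism of a manifold of dimension at most three is a limit of diffeomorphisms, by Munkres \cite{Munkres}. This fails in dimension four, by Donaldson and Sullivan \cite{DS}.

In dimension one, the answer depends on the regularity. Kopell's lemma \cite{Kopell} says that if $f$ and $g$ are commuting $C^2$ diffeomorphisms of $[0,1)$, and $f$ has no fixed point in $(0,1)$ while $g$ has one, then $g$ is the identity. This obstructs approximation by $C^2$ actions; compare the remarks of Rosenberg and Thurston \cite{RT} on foliations. The lemma is false in class $C^1$, as Pixton showed \cite{Pixton}. Following work of Farb and Franks \cite{FF}, Parkhe \cite{Parkhe} proved that every orientation-preserving action of a finitely generated nilpotent group on a one-manifold is conjugate to a $C^1$ action. Approximating the conjugacy by diffeomorphisms, one sees that all such actions of $\Z^k$ are approximable.

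In higher dimensions, the obstructions that we know of answer different questions. Harrison \cite{Harrison} constructs diffeomorphisms which are not conjugate to smoother ones, which does not prevent approximation. Thurston's stability theorem \cite{Thurston} restricts $C^1$ actions, but says nothing against free abelian groups. Nakamura \cite{Nakamura} finds a non-smoothable action of $\Z^2$ with smoothable generators on a particular four-manifold, for global reasons. Regarding Question \ref{q:fields}, Lipschitz plane fields obey a Frobenius theorem \cite{Simic}, and local approximation by involutive $C^1$ plane fields is one route to theorems of this kind \cite{LTW}. As far as we know, neither question has been answered before.

Our method draws on three sources. Asymptotic linking numbers go back to Arnold \cite{Arnold}. Gambaudo and Ghys \cite{GG} studied them for diffeomorphisms, using differentiability to control pairs of nearby points. For flows on three-manifolds, the continuity of linking as a function of invariant measures appears in the work of Contreras and Iturriaga \cite{CI} and of Ghys \cite{Ghys}. Finally, Handel \cite{Handel} and Franks, Handel and Parwani \cite{FHP1,FHP2} exploit the fact that a $C^1$ surface diffeomorphism is isotopically trivial near an accumulation point of its fixed set. This last fact is the closest precursor of Theorem \ref{thm:kopell} below.

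\subsection{Traps and their linking numbers}

Put $d=n-1$, and let $g_1,\dots,g_d$ be commuting orientation-preserving topological embeddings of $\R^n$ into itself. A \emph{trap} is a compact contractible set which every $g_i$ maps into itself. Given traps $A,B,C$ with $A$ disjoint from $B\cup C$, we define in Section \ref{sec:linking} an integer
\[
\lk(A;B,C)\in\Z .
\]
If $n=2$ and the traps are fixed points of a homeomorphism $g_1$, it is the number of turns that $B$ makes around $A$, minus the number that $C$ makes, along an isotopy from the identity to $g_1$. We work with traps because a ball which is mapped into its interior remains a trap after a $C^0$-small perturbation. Common fixed points have no such stability.

\subsection{Main result: A Kopell lemma in higher dimensions}

All three theorems above rest on the following statement.

\begin{thm}\label{thm:kopell}
Let $g_1,\dots,g_{n-1}$ be commuting orientation-preserving $C^1$ embeddings of $\R^n$ into itself, where $n\geq2$. Let $D_1,D_2,\dots$ be pairwise disjoint traps with bounded union. Suppose that each $D_j$ contains traps $A_j,B_j,C_j$, with $A_j$ disjoint from $B_j\cup C_j$. Then
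\[
\lk(A_j;B_j,C_j)=0\qquad\text{for all but finitely many } j.
\]
\end{thm}

To see the analogy with Kopell's lemma, let $f$ be an embedding which commutes with the $g_i$, and let $D$ be a trap whose images $f^j(D)$, $j\geq0$, are pairwise disjoint and stay in a bounded set. The theorem implies that no traps inside $D$ are linked. This is a weaker conclusion than Kopell's, but it requires only one derivative of the $g_i$ and none of $f$.

The planar counterexample is now easy to describe. The map $f$ pushes a disc $D$ towards a sink, and $g_1$ performs a full twist in each disc $f^j(D)$. A perturbation controls only finitely many of these discs directly. The commutation relation, however, copies the twist from the first disc to all the others.

Theorem \ref{thm:kopell} is a consequence of a continuity property. In its statement, the maps act diagonally on pairs of points.

\begin{thm}\label{thm:continuity}
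Let $g_1,\dots,g_{n-1}$ be as in Theorem \ref{thm:kopell}, and let $K\subset\R^n$ be a compact set which they map into itself. There is a weak-$*$ continuous function $\Lk$ on the space of invariant probability measures on $K\times K$ such that
\begin{equation}\label{eq:Lk}
\Lk(\alpha\otimes\beta)-\Lk(\alpha\otimes\gamma)=\lk(A;B,C)
\end{equation}
whenever $A,B,C\subset K$ are traps, $A$ is disjoint from $B\cup C$, and $\alpha,\beta,\gamma$ are invariant probability measures on $A,B,C$, respectively.
\end{thm}

The point is that continuity holds even at measures which charge the diagonal. This is needed because the traps $D_j$ may shrink to a point.

\begin{rem}
We leave the following cases open.
\begin{enumerate}
\item Our linking number needs $n-1$ maps, and one more map is needed to copy it. We do not know whether Theorem \ref{thm:local} holds for $2\leq k<n$.
\item The hypotheses on the Euler characteristic and the isotopy class in Theorem \ref{thm:generic} serve only to produce finite orbits; see Proposition \ref{prop:finite}. On the torus and the Klein bottle, non-approximable actions exist by Theorem \ref{thm:local}, but we do not know whether they are dense.
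\item Our examples have attractors. We make no claim about volume-preserving actions.
\end{enumerate}
\end{rem}

\noindent\textbf{Structure of the paper.}
Section \ref{sec:prelim} collects what we need about suspensions and invariant measures. Linking numbers of traps are defined in Section \ref{sec:linking}. In Section \ref{sec:continuity} we prove Theorems \ref{thm:continuity} and \ref{thm:kopell}. Section \ref{sec:example} contains the construction behind Theorem \ref{thm:local}. From it we deduce Theorem \ref{thm:generic} in Section \ref{sec:generic} and Theorem \ref{thm:fields} in Section \ref{sec:fields}.

\medskip
\noindent\textbf{Convention:} We always have $n\geq 2$ and $d=n-1$. Manifolds are smooth and have no boundary unless we say otherwise. Homology has integer coefficients, cohomology has real coefficients, and measures are finite positive Borel measures.

\section{Preliminaries}\label{sec:prelim}

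We recall how an invariant measure of $d$ commuting maps can be paired with a cohomology class of their suspension. This is the asymptotic cycle of Schwartzman \cite{Schwartzman} and Ruelle--Sullivan \cite{RS}, in a form which requires neither differentiability nor invertibility.

\subsection{Suspensions}

A \emph{system} is a metrizable space $X$ with $d$ commuting continuous maps $g_1,\dots,g_d:X\to X$. For $m\in\N^d$ we write $g^m=g_1^{m_1}\cdots g_d^{m_d}$. A subset is \emph{invariant} if every $g_i$ maps it into itself.

The \emph{suspension} $EX$ is the quotient of $[0,1]^d\times X$ by the relations
\[
(s,x)\sim(s-e_i,\,g_i(x))\qquad\text{whenever } s_i=1 .
\]
It projects to $\T^d=\R^d/\Z^d$ and contains $X=\{0\}\times X$ as a fiber. An equivariant map $p$ induces a map $Ep$ of suspensions. We only suspend spaces with the homotopy type of a finite complex. Then $EX$ also has such a homotopy type, because it arises from $X$ by forming a mapping torus $d$ times.

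\begin{lem}\label{lem:suspension}
\begin{enumerate}
\item If an equivariant map $p$ is a homology isomorphism, then so is $Ep$.
\item If $X$ has the homology of $S^d$ and every $g_i$ acts trivially on $H_d(X)$, then the sequence
\[
0\to H_d(X)\to H_d(EX)\to H_d(\T^d)\to 0
\]
is exact.
\end{enumerate}
\end{lem}

\begin{proof}
Filter $EX$ by the preimages of the skeleta of the standard cell structure on $\T^d$. This gives a natural spectral sequence with $E^1_{a,b}=\Lambda^a\Z^d\otimes H_b(X)$, converging to $H_{a+b}(EX)$. Its first differential is the Koszul differential of the operators $(g_i)_*-1$. The first assertion follows by comparison of spectral sequences.

In the second situation, the first differential vanishes and only the rows $b=0$ and $b=d$ are non-zero. A differential between these rows lowers $a$ by $d+1$, and so it vanishes because $0\leq a\leq d$. The terms of total degree $d$ give the stated sequence.
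\end{proof}

If $X$ is contractible, the first assertion applies to the map from $X$ to a point. In that case we let $[X]\in H_d(EX)$ be the class which projects to the fundamental class of $\T^d$.

\subsection{Invariant measures and asymptotic cycles}

We use two standard facts about measures on compact metrizable spaces. Every measure can be lifted along a continuous surjection. In addition, by the Markov--Kakutani theorem, a non-empty weak-$*$ compact convex set of measures which is mapped into itself by every $(g_i)_*$ contains an invariant measure. In particular, every non-empty compact system carries an invariant probability measure, and invariant measures lift to invariant measures along equivariant surjections of compact systems.

A real singular cochain is \emph{continuous} if it is a continuous function on the space of singular simplices with the compact-open topology.

\begin{thm}[{Frigerio \cite[Theorem 1.1]{Frigerio}}]\label{thm:frigerio}
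If a space has the homotopy type of a metrizable, locally contractible space, then the inclusion of its continuous cochains into all singular cochains induces an isomorphism in cohomology.
\end{thm}

\begin{lem}\label{lem:pairing}
Let $X$ be a system. To every $\xi\in H^d(EX)$ and every compactly supported invariant measure $\lambda$ on $X$ one can assign a real number $\langle\xi,\lambda\rangle$ with the following properties.
\begin{enumerate}
\item For each $\xi$ there is a continuous function $\psi$ on $X$ such that $\langle\xi,\lambda\rangle=\int\psi\,d\lambda$ for all $\lambda$.
\item If $p$ is equivariant, then $\langle\xi,p_*\lambda\rangle=\langle(Ep)^*\xi,\lambda\rangle$.
\item If $X$ is contractible and $\lambda$ is a probability measure, then $\langle\xi,\lambda\rangle=\xi([X])$.
\end{enumerate}
\end{lem}

\begin{proof}
Consider the fundamental chain of the cube $[0,1]^d$ given by the sum of affine simplices
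\[
Q=\sum_{\tau\in\mathfrak S_d}\operatorname{sgn}(\tau)\,
[\,0,\ e_{\tau(1)},\ e_{\tau(1)}+e_{\tau(2)},\ \dots,\ e_1+\dots+e_d\,],
\]
and let $Q_i$ be the analogous chain of the face $\{s_i=0\}$. Write $Q(x)$ and $Q_i(x)$ for their images in $EX$ under $s\mapsto(s,x)$. The simplices of these chains depend continuously on $x$, and
\[
\partial Q(x)=\sum_{i=1}^d(-1)^{i-1}\bigl(Q_i(g_i(x))-Q_i(x)\bigr).
\]
By Theorem \ref{thm:frigerio}, the class $\xi$ is represented by a continuous cocycle $\zeta$. Put $\psi(x)=\zeta(Q(x))$ and $\langle\xi,\lambda\rangle=\int\psi\,d\lambda$.

By the same theorem, any other continuous representative differs from $\zeta$ by the coboundary of a continuous cochain. This changes $\psi$ by a function $\sum_i(\psi_i\circ g_i-\psi_i)$ with each $\psi_i$ continuous, and so it does not change the integral. The first two properties are now immediate. If $X$ is contractible, then $\xi$ is pulled back from $\T^d$, the suspension of a point. The third property therefore follows from the second, since $Q$ maps to a fundamental cycle of $\T^d$.
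\end{proof}

\section{Linking numbers of traps}\label{sec:linking}

This section is purely topological. Let $\Omega$ be $\R^n$ or an open round ball in $\R^n$, and let $g_1,\dots,g_d$ be commuting orientation-preserving embeddings of $\Omega$ into itself. As before, a trap is a compact contractible invariant subset.

Since the $g_i$ are injective, they act diagonally on the configuration space
\[
\Conf=\{(x,y)\in\Omega\times\Omega: x\neq y\}.
\]
The map $(x,y)\mapsto(y-x)/|y-x|$ is a homotopy equivalence from $\Conf$ to $S^d$. A generator of $H_d(\Conf)$ is represented by the product of a point $x$ with a sphere around $x$. An embedding of $\Omega$ multiplies this generator by its local degree, so the $g_i$ preserve it. Let $\sigma\in H_d(E\Conf)$ be its image. By Lemma \ref{lem:suspension}, the class $\sigma$ has infinite order and generates the kernel of $H_d(E\Conf)\to H_d(\T^d)$.

If $A$ and $B$ are disjoint traps, then $A\times B$ is a contractible invariant subset of $\Conf$. We denote the image of $[A\times B]$ in $H_d(E\Conf)$ by $[A,B]$. This class projects to the fundamental class of $\T^d$, so the following definition makes sense.

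\begin{definition}
Let $A,B,C$ be traps with $A$ disjoint from $B\cup C$. Their \emph{linking number} is the integer $\lk(A;B,C)$ determined by
\[
[A,B]-[A,C]=\lk(A;B,C)\,\sigma .
\]
\end{definition}

Up to sign, this number is unchanged if we conjugate the system by a homeomorphism from $\Omega$ to $\R^n$.

\begin{lem}\label{lem:lk}
\begin{enumerate}
\item If $B$ and $C$ lie in a common trap $D$ which is disjoint from $A$, then $\lk(A;B,C)=0$.
\item If $f:\Omega\to\Omega$ is an embedding which commutes with all the $g_i$, then $f$ maps traps to traps, and $\lk(f(A);f(B),f(C))=\pm\lk(A;B,C)$.
\end{enumerate}
\end{lem}

\begin{proof}
In the first case, both $[A,B]$ and $[A,C]$ equal $[A,D]$. In the second, $f\times f$ is an equivariant self-map of $\Conf$. Its suspension sends $[A,B]$ to $[f(A),f(B)]$, sends $[A,C]$ to $[f(A),f(C)]$, and sends $\sigma$ to $\pm\sigma$.
\end{proof}

\section{Continuity of linking in class \texorpdfstring{$C^1$}{C1}}\label{sec:continuity}

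In this section $\Omega=\R^n$, and the $g_i$ are $C^1$ embeddings, that is, injective $C^1$ maps with invertible derivative. We extend the action on $\Conf$ to the blow-up of the diagonal, and then show that the additional directions do not affect the pairing of Lemma \ref{lem:pairing}.

\subsection{Blowing up the diagonal}

Let $\Bl=\R^n\times S^d\times[0,\infty)$, and define
\[
\pr:\Bl\to\R^n\times\R^n,\qquad \pr(x,v,r)=(x,x+rv).
\]
This map is proper and surjective. It identifies $\{r>0\}$ with $\Conf$, and it sends the boundary $\partial\Bl=\{r=0\}$ onto the diagonal.

For a $C^1$ embedding $g$, put
\[
L(x,v,r)=\int_0^1 Dg(x+trv)\,v\;dt .
\]
This vector depends continuously on $(x,v,r)$ and never vanishes. Indeed, it equals $(g(x+rv)-g(x))/r$ for $r>0$, and $Dg(x)v$ for $r=0$. Thus
\[
(x,v,r)\longmapsto\bigl(g(x),\ L/|L|,\ r|L|\bigr)
\]
is a continuous extension of $g\times g$ from $\Conf$ to $\Bl$. The extensions of the $g_i$ commute, because $\Conf$ is dense. In this way $\Bl$ becomes a system and $\pr$ becomes equivariant. Both $\partial\Bl$ and its complement are invariant.

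\begin{lem}\label{lem:directions}
Let $\lambda_0,\lambda_1$ be compactly supported invariant measures on $\Bl$ such that $\pr_*\lambda_0=\pr_*\lambda_1$. Then $\langle\xi,\lambda_0\rangle=\langle\xi,\lambda_1\rangle$ for every $\xi\in H^d(E\Bl)$.
\end{lem}

\begin{proof}
The two measures agree on $\Conf$, where $\pr$ is injective. Their restrictions to $\Conf$ and to $\partial\Bl$ are again invariant. Subtracting the common part, we may assume that both measures live on $\partial\Bl=\R^n\times S^d$ and have the same image $\nu$ in $\R^n$. The support $K$ of $\nu$ is compact and invariant.

We join two directions by an arc inside a half-plane. Let $\mathcal H$ be the space of tuples $(x,v,w,t)$, where $x\in\R^n$, the pair $(v,w)$ is orthonormal, and $t\in[0,\pi]$. Such a tuple is the same thing as a point $x$ together with the following data in the tangent space at $x$:
\begin{itemize}
\item the closed half-plane $\R v+\R_{\geq0}w$;
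\item one of its two boundary rays, namely $\R_{\geq0}v$;
\item a ray in the half-plane, namely the one through $(\cos t)v+(\sin t)w$.
\end{itemize}
Invertible linear maps act continuously on such data. Hence the derivatives of the $g_i$ make $\mathcal H$ a system, and the maps $p_0,p_1:\mathcal H\to\partial\Bl$ given by
\[
p_0(x,v,w,t)=(x,v),\qquad p_1(x,v,w,t)=\bigl(x,(\cos t)v+(\sin t)w\bigr)
\]
are equivariant.

The subset $\mathcal H_0=\{t=0\}$ is invariant, and its inclusion in $\mathcal H$ is a homotopy equivalence. By Lemma \ref{lem:suspension}, restriction from $H^d(E\mathcal H)$ to $H^d(E\mathcal H_0)$ is an isomorphism. Since $p_0=p_1$ on $\mathcal H_0$, we conclude that
\begin{equation}\label{eq:same-class}
(Ep_0)^*\xi=(Ep_1)^*\xi .
\end{equation}

Let $\mathcal H_K\subset\mathcal H$ be the compact invariant subset lying over $K$. Consider the set of measures $\mu$ on $\mathcal H_K$ with $(p_0)_*\mu=\lambda_0$ and $(p_1)_*\mu=\lambda_1$. It is compact and convex, and every $(g_i)_*$ maps it into itself. It is also non-empty. To see this, disintegrate $\lambda_0$ and $\lambda_1$ over $\nu$ and form the fiberwise product, which is a measure on $K\times S^d\times S^d$. This measure lifts to $\mathcal H_K$, because any two rays lie in a closed half-plane whose boundary contains the first one.

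We may therefore choose $\mu$ to be invariant. Lemma \ref{lem:pairing} and \eqref{eq:same-class} then give
\[
\langle\xi,\lambda_0\rangle=\langle(Ep_0)^*\xi,\mu\rangle=\langle(Ep_1)^*\xi,\mu\rangle=\langle\xi,\lambda_1\rangle .\qedhere
\]
\end{proof}

\subsection{Proofs of Theorems \ref{thm:continuity} and \ref{thm:kopell}}

\begin{proof}[Proof of Theorem \ref{thm:continuity}]
The inclusion $\Conf\subset\Bl$ is a homotopy equivalence. By Lemma \ref{lem:suspension}, we may identify the homology groups of the two suspensions. As $\sigma$ has infinite order, there is a class $\xi\in H^d(E\Bl)$ with $\xi(\sigma)=1$.

Let $\mathcal M$ and $\widehat{\mathcal M}$ be the spaces of invariant probability measures on the compact systems $K\times K$ and $\pr^{-1}(K\times K)$, respectively. The map $\pr_*:\widehat{\mathcal M}\to\mathcal M$ is a continuous surjection of compact metrizable spaces, and hence a quotient map. The function $\lambda\mapsto\langle\xi,\lambda\rangle$ is continuous on $\widehat{\mathcal M}$ by Lemma \ref{lem:pairing}, and it is constant on the fibers of $\pr_*$ by Lemma \ref{lem:directions}. It therefore descends to a continuous function $\Lk$ on $\mathcal M$.

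The measure $\alpha\otimes\beta$ is invariant and lives on the contractible system $A\times B\subset\Conf$. By Lemma \ref{lem:pairing}, we have $\Lk(\alpha\otimes\beta)=\xi([A,B])$, and likewise $\Lk(\alpha\otimes\gamma)=\xi([A,C])$. Subtracting gives \eqref{eq:Lk}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:kopell}]
Suppose the conclusion fails. After discarding some of the traps, we have $\lk(A_j;B_j,C_j)\neq0$ for all $j$. Let $K$ be the closure of $\bigcup_jD_j$, which is compact and invariant. Choose invariant probability measures $\alpha_j,\beta_j,\gamma_j$ on $A_j,B_j,C_j$. Passing to a subsequence, we may assume that they converge to measures $\alpha,\beta,\gamma$ on $K$.

As $i$ and $j$ tend to infinity, $\alpha_i\otimes\beta_j$ converges to $\alpha\otimes\beta$, and $\alpha_i\otimes\gamma_j$ converges to $\alpha\otimes\gamma$. By Theorem \ref{thm:continuity},
\[
\lim_{i,j\to\infty}\lk(A_i;B_j,C_j)=\Lk(\alpha\otimes\beta)-\Lk(\alpha\otimes\gamma).
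\]
For $i\neq j$, the traps $B_j$ and $C_j$ lie in $D_j$, which is disjoint from $A_i$. The linking number is then zero by Lemma \ref{lem:lk}. For $i=j$, it is a non-zero integer. So the limit cannot exist, a contradiction.
\end{proof}

\section{An action which is not approximable}\label{sec:example}

We first build $d$ commuting maps with three traps whose linking survives perturbation. We then copy this configuration along the orbit of one more map, as in the one-dimensional examples of \cite{Pixton}.

\subsection{A twisting block}\label{sec:block}

The torus $\T^d$ embeds in $\R^n$ as a hypersurface. Let $N\cong\T^d\times[-1,1]$ be a closed tubular neighborhood of it, with coordinates $(\theta,r)$. Choose a smooth function $\phi:[-1,1]\to[0,1]$ which vanishes near $\pm1$ and equals $1$ near $0$. The vector fields $Y_i=\phi(r)\,\partial_{\theta_i}$, extended by zero, generate a smooth action of $\R^d$ on $\R^n$. On $N$ it is given by
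\[
G_s(\theta,r)=(\theta+\phi(r)s,\ r).
\]
Let $N_1\subset N$ be the interior of the set $\{\phi=1\}$. The maps $G_{e_i}$ are the identity on the open set $N_1\cup(\R^n\setminus N)$.

Choose $\delta>0$ and closed round balls as follows:
\begin{itemize}
\item $D$ contains $N$ in its interior;
\item $A^+$ has radius $3\delta$ and center $a$, and lies in the bounded component of $\R^n\setminus N$;
\item $A$ is a smaller ball with center $a$;
\item $B\subset N_1$ is centered at a point $b$ of the torus $\{r=0\}$, and is so small that $|G_s(y)-G_s(b)|\leq\delta$ for all $y\in B$ and $s\in\R^d$;
\item $C\subset\Int D$ has center $c$ and radius at most $\delta$, and lies in the unbounded component of $\R^n\setminus N$.
\end{itemize}
The condition on $B$ can be met because $G_s$ is $\Z^d$-periodic in $s$ on $N_1$. Put $W=D\setminus\Int A^+$. This spherical shell contains $N$, $B$ and $C$, and every $G_s$ preserves it.

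\begin{lem}\label{lem:block}
There is an $\varepsilon>0$ with the following property. Let $\Omega$ be an open round ball containing $D$, and let $g_1,\dots,g_d$ be commuting orientation-preserving embeddings of $\Omega$ into itself. Suppose that $A,B,C,D,W$ are invariant, and that $|g_i-G_{e_i}|<\varepsilon$ on $D$ for every $i$. Then $\lk(A;B,C)=\pm1$.
\end{lem}

\begin{proof}
The inclusion $A\times W\subset\Conf$ is a homotopy equivalence. By Lemma \ref{lem:suspension}, the identity
\begin{equation}\label{eq:in-shell}
[A\times B]-[A\times C]=\lk(A;B,C)\,\sigma
\end{equation}
therefore holds in $H_d(E(A\times W))$, where $\sigma$ is represented by the sphere $\{a\}\times\partial D$ in the fiber over $0$.

For $m\in\{0,1\}^d$, let $w_m(s)=\prod_{m_i=1}s_i\prod_{m_i=0}(1-s_i)$. These functions form a partition of unity on $[0,1]^d$. Define
\[
U(s,x,y)=\sum_{m\in\{0,1\}^d}w_m(s)\,G_{s-m}\bigl(g^m(y)\bigr),
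\qquad (s,x,y)\in[0,1]^d\times A\times W .
\]
If $s_i=1$, only the terms with $m_i=1$ contribute. Since the maps $g_1,\dots,g_d$ commute, this gives
\[
U(s,x,y)=U(s-e_i,\,g_i(x),\,g_i(y)).
\]
Hence $U$ descends to $E(A\times W)$. By uniform continuity, we can choose $\varepsilon$, depending only on the block, so that
\[
|U(s,x,y)-G_s(y)|<\delta .
\]
As $G_s(y)\in W$, we have $|G_s(y)-a|\geq3\delta$. Thus $U$ takes values in $\R^n\setminus\{a\}$.

We apply $U_*$ to \eqref{eq:in-shell}. Since $U(0,x,y)=y$, the class $U_*\sigma$ generates $H_d(\R^n\setminus\{a\})\cong\Z$. On $E(A\times C)$ we have $|U-c|<2\delta$, so $U$ is null-homotopic there and $U_*[A\times C]=0$. On $E(A\times B)$ we have $|U-G_s(b)|<2\delta$. There, $U$ is homotopic along straight lines in $\R^n\setminus\{a\}$ to the projection onto $\T^d$ followed by $s\mapsto G_s(b)$. The latter map parametrizes the embedded torus $\{r=0\}$, which encloses $a$. So $U_*[A\times B]$ is a generator, and the lemma follows.
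\end{proof}

The boundaries of $A,B,C,D,W$ are made up of five disjoint spheres, all contained in $N_1\cup(\R^n\setminus N)$. Choose a smooth vector field $Z$, compactly supported in this open set, which points strictly into each of $A,B,C,D,W$ along its boundary. Its flow $\Xi_t$ commutes with every $G_{e_i}$, because the supports are disjoint. After scaling $Z$ down, we have:
\begin{equation}\label{eq:strict}
\parbox{0.8\textwidth}{each map $G_{e_i}\Xi_1$ is within $\varepsilon/2$ of $G_{e_i}$, and sends each of the sets $A,B,C,D,W$ into its own interior.}
\end{equation}
Let $\Delta$ be a closed round ball whose interior contains $D$ and the support of $Z$.

\subsection{Copying the block}\label{sec:copying}

Fix a point $q\neq0$ in $\R^n$. Choose a smooth compactly supported vector field $X$ which equals $-x$ near $0$, equals $x-q$ near $q$, and is a positive multiple of $-q$ along the open segment between these two points. Let $F_t$ be its flow, and let $V$ be a closed round ball about $0$ on which $X=-x$.

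The open set $\Int V\setminus F_1(V)$ meets the segment, and so it meets the basin of the source $q$. After moving the block by a similarity, we may assume that $\Delta$ lies in the intersection of these two open sets. The balls $F_j(\Delta)$, $j\in\Z$, are then pairwise disjoint. They converge to $0$ as $j\to+\infty$ and to $q$ as $j\to-\infty$. Put
\[
\widetilde Y_i=\sum_{j\in\Z}(F_j)_*Y_i,\qquad
\widetilde Z=\sum_{j\in\Z}(F_j)_*Z .
\]
These vector fields are invariant under $F_1$ and smooth away from $\{0,q\}$. They are also Lipschitz. Indeed, for large $|j|$ the map $F_1$ sends $F_j(\Delta)$ to $F_{j+1}(\Delta)$ by a homothety, and pushing forward by a homothety does not change the Lipschitz constant of a vector field. So the summands have disjoint supports and bounded Lipschitz constants.

Let $\widetilde G_s$ be the action of $\R^d$ generated by the $\widetilde Y_i$, and let $\widetilde\Xi_t$ be the flow of $\widetilde Z$. Both commute with $F_1$, and $\widetilde\Xi_t$ commutes with every $\widetilde G_{e_i}$.

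Finally, let $\Omega$ be an open round ball containing the support of $X$. Choose a smooth compactly supported vector field $R$ which points strictly into $\Omega$ along $\partial\Omega$, and whose support is disjoint from that of $X$. Its flow $\Theta_t$ commutes with all the flows above. We define
\begin{equation}\label{eq:model}
g_i=\widetilde G_{e_i}\,\widetilde\Xi_1\,\Theta_1\quad(1\leq i\leq d),
\qquad f=F_1\,\Theta_1 .
\end{equation}
These are $n$ commuting, compactly supported homeomorphisms of $\R^n$. Given an $n$-manifold $M$, we use a chart to regard a ball containing their supports as a subset of $M$.

\begin{prop}\label{prop:robust}
Let $g_1',\dots,g_d',f'$ be commuting homeomorphisms of $M$. If they are sufficiently close to $g_1,\dots,g_d,f$ on the compact set $\overline\Omega$, then at least one of the $g_i'$ is not a $C^1$ diffeomorphism.
\end{prop}

\begin{proof}
The following conditions hold for the maps \eqref{eq:model}, in view of \eqref{eq:strict}. They are open under uniform perturbation on $\overline\Omega$, so we may assume that they hold for the perturbed maps:
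\begin{enumerate}
\item all $n$ maps send $\overline\Omega$ into $\Omega$ and preserve orientation there;
\item each $g_i'$ sends each of $A,B,C,D,W$ into its own interior, and $|g_i'-G_{e_i}|<\varepsilon$ on $D$;
\item $f'(V)\subset\Int V$ and $f'(V)\cap D=\emptyset$.
\end{enumerate}
Consider the system $g_1',\dots,g_d'$ on $\Omega$. By Lemma \ref{lem:block}, we have $\lk(A;B,C)=\pm1$.

For $j\geq0$, let $A_j,B_j,C_j,D_j$ be the images of $A,B,C,D$ under $(f')^j$. By Lemma \ref{lem:lk}, they are traps and $\lk(A_j;B_j,C_j)=\pm1$. Since $D\subset V\setminus f'(V)$, we have
\[
D_j\subset (f')^j(V)\setminus(f')^{j+1}(V).
\]
Hence the $D_j$ are pairwise disjoint, and they all lie in the compact subset $V$ of $\Omega$. If all the $g_i'$ were $C^1$ diffeomorphisms, then identifying $\Omega$ with $\R^n$ by a diffeomorphism would contradict Theorem \ref{thm:kopell}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:local}]
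Place the maps \eqref{eq:model} in the given ball, and let the remaining $k-n$ generators act trivially. By Proposition \ref{prop:robust}, the resulting action is not approximable. Each generator is a composition of time-one maps of compactly supported Lipschitz vector fields. It is therefore bi-Lipschitz, and mollifying the vector fields exhibits it as a limit of diffeomorphisms. The generators fix the two points $0$ and $q$ and are smooth away from them.
\end{proof}

\section{Density of non-approximable actions}\label{sec:generic}

We now insert the example of Section \ref{sec:example} into an arbitrary $C^1$ action, along a finite orbit.

\subsection{Opening up a finite orbit}

\begin{lem}\label{lem:linear}
Every representation $L:\Z^k\to GL_n(\R)$ can be joined by a path of representations to one which, in a suitable basis, is diagonal with entries $\pm1$.
\end{lem}

\begin{proof}
In a basis adapted to a composition series, $L$ is block upper triangular with irreducible diagonal blocks. Scaling the off-diagonal blocks to zero, by conjugating with block scalar matrices, joins $L$ to its block diagonal part. An irreducible real representation of an abelian group is a character with values in $\R^*$ or $\mathbb C^*$. As $\Z^k$ is free abelian, such a character can be deformed to one with values in $\{\pm1\}$, respectively to the trivial character.
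\end{proof}

\begin{prop}\label{prop:finite}
Let $M$ be a closed $n$-manifold and let $k\geq n$. Every $C^1$ action $\rho$ of $\Z^k$ on $M$ which has a finite orbit is a limit of actions which are not approximable.
\end{prop}

\begin{proof}
\emph{Step 1 (blowing up the orbit).} Let $P$ be a finite orbit, let $p\in P$, and let $\Lambda\cong\Z^k$ be the stabilizer of $p$. Form a compact manifold with boundary $\widehat M$ by replacing each point of $P$ with its sphere of tangent directions. Since $\rho$ is $C^1$, it extends continuously to $\widehat M$.

Let $L$ be the representation of $\Lambda$ on $T_pM$. By Lemma \ref{lem:linear}, there are an identification $T_pM=\R^n$ and a path of representations $L_r$, $r\in[0,1]$, such that $L_1=L$, such that $L_r=L_0$ for $r\leq1/2$, and such that $L_0$ is diagonal with entries $\pm1$. Let $\Lambda$ act on the closed unit ball $\mathbb B\subset\R^n$ by
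\[
\lambda\cdot(rv)=r\,\frac{L_r(\lambda)v}{|L_r(\lambda)v|},\qquad r\in[0,1],\ v\in S^d .
\]
On $\partial\mathbb B$, this is the action on directions at $p$. We can therefore glue the induced $\Z^k$-space $\Z^k\times_\Lambda\mathbb B$ equivariantly to $\widehat M$. This attaches one ball for each point of $P$. We obtain an action on a closed topological manifold $M'$, and an equivariant map $\kappa:M'\to M$ which collapses the attached balls.

\emph{Step 2 (inserting the example).} The kernel $\Lambda'$ of $L_0$ has finite index in $\Z^k$, so $\Lambda'\cong\Z^k$. Choose a small open round ball $O\subset\frac12\mathbb B$ which is contained in an open orthant. Its images under the finite group $L_0(\Lambda)$ are pairwise disjoint. Thus the union of all translates of $O$ in $M'$ is the induced space $\Z^k\times_{\Lambda'}O$, where $\Lambda'$ acts trivially on $O$.

Replace this trivial action by the compactly supported action from the proof of Theorem \ref{thm:local}, and induce it to $\Z^k\times_{\Lambda'}O$. The action is unchanged outside a compact subset of this open set. We therefore get a new action $\rho'$ on $M'$, for which $\kappa$ is still equivariant.

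\emph{Step 3 (returning to $M$).} There are homeomorphisms $h:M'\to M$, arbitrarily close to $\kappa$, whose restrictions to $O$ are smooth embeddings. To construct them, use polar coordinates at each point of $P$ which are compatible with the gluing. For small $\eta>0$, map the attached ball linearly onto $\{r\leq\eta\}$, and map the collar $\{0\leq r\leq2\eta\}$ of $\widehat M$ radially onto $\{\eta\leq r\leq2\eta\}$.

For $m\in\Z^k$ and $x\in M'$, the equivariance of $\kappa$ gives
\[
\operatorname{dist}\bigl(h\rho'(m)x,\ \rho(m)hx\bigr)\leq
\operatorname{dist}\bigl(h\rho'(m)x,\ \kappa\rho'(m)x\bigr)+
\operatorname{dist}\bigl(\rho(m)\kappa x,\ \rho(m)hx\bigr).
\]
Hence $h\rho'h^{-1}$ converges to $\rho$ as $h$ converges to $\kappa$. If $h\rho'h^{-1}$ were approximable, then so would be its restriction to $\Lambda'$. This is excluded by Proposition \ref{prop:robust}, applied in the chart $h(O)$.
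\end{proof}

\subsection{Proof of Theorem \ref{thm:generic}}

Finite orbits on surfaces are provided by the following results.

\begin{thm}[{Franks--Handel--Parwani \cite[Theorem 1.1]{FHP1}, \cite[Theorem 1.1]{FHP2}}]\label{thm:FHP}
An abelian group of orientation-preserving $C^1$ diffeomorphisms of $S^2$ has a subgroup of index at most two with a common fixed point. An abelian group of $C^1$ diffeomorphisms isotopic to the identity of a closed oriented surface of genus at least two has a common fixed point.
\end{thm}

It follows that if $\chi(S)\neq0$, then every $C^1$ action of $\Z^k$ on $S$ by maps isotopic to the identity has a finite orbit. For non-orientable $S$, apply the theorem to the orientation-preserving lifts to the orientation double cover. These lifts commute and are isotopic to the identity.

The approximable actions form a closed set by definition. Suppose that they contain a non-empty open subset $\mathcal U$ of $\operatorname{Hom}(\Z^k,\Homeo_0(S))$. Since $\Homeo_0(S)$ is open in $\Homeo(S)$, the set $\mathcal U$ is open in $\mathcal A_k(S)$. It therefore contains a $C^1$ action, and this action has a finite orbit. By Proposition \ref{prop:finite}, the set $\mathcal U$ also contains an action which is not approximable, a contradiction.\qed

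\section{Commuting vector fields and foliations}\label{sec:fields}

It remains to prove Theorem \ref{thm:fields}. We realize the action \eqref{eq:model} as the holonomy of a Lipschitz foliation of $\T^n\times M$, keeping the notation of Section \ref{sec:copying}.

\subsection{Suspending the example}

Write points of $\R^n=\R^d\times\R$ as $(s,t)$, and put $\bar s=s_1+\dots+s_d$. Define homeomorphisms of $M$ by
\[
H_{s,t}=F_t\,\widetilde G_s\,\widetilde\Xi_{\bar s}\,\Theta_{\bar s+t}.
\]
The commutation relations of Section \ref{sec:copying} give
\begin{equation}\label{eq:holonomy}
H_{0,0}=\operatorname{id},\qquad H_{s+e_i,t}=H_{s,t}\,g_i,\qquad H_{s,t+1}=H_{s,t}\,f .
\end{equation}
For each $x\in M$, the graph of $(s,t)\mapsto H_{s,t}(x)$ is tangent to the vector fields
\[
\mathcal X_i=\partial_{s_i}+(F_t)_*\bigl(\widetilde Y_i+(\widetilde G_s)_*\widetilde Z\bigr)+R\quad(1\leq i\leq d),
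\qquad
\mathcal X_n=\partial_t+X+R .
\]
Here $(\widetilde G_s)_*\widetilde Z$ stands for $\sum_j(F_j)_*(G_s)_*Z$.

The family $(G_s)_*Z$ is smooth, is $\Z^d$-periodic in $s$, and is supported in $\Delta$. The homothety argument of Section \ref{sec:copying} shows that the sum is Lipschitz in $x$, uniformly in $s$. Its derivatives in $s$ are sums of the same kind, and so they are bounded. The sum is also invariant under $F_1$, as is $\widetilde Y_i$. Consequently, $\mathcal X_1,\dots,\mathcal X_n$ descend to Lipschitz vector fields on $\T^n\times M$.

These fields project to the coordinate fields of $\T^n$, so they are pointwise independent. Their flows commute, because they act on each graph by translation of the parameter $(s,t)$. By \eqref{eq:holonomy}, their time-one maps restrict to $g_1,\dots,g_d,f$ on the fiber $\{0\}\times M$.

\subsection{Proof of Theorem \ref{thm:fields}}

Suppose that $\mathcal F$ is a $C^1$ foliation whose tangent planes are uniformly close to the span of the $\mathcal X_i$. Then $\mathcal F$ is transverse to the fibers of $\T^n\times M\to\T^n$. Its tangent planes are spanned by unique continuous vector fields $\mathcal X_i'$ which project to the coordinate fields, and $\mathcal X_i'$ is uniformly close to $\mathcal X_i$.

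Since $M$ is closed, paths in $\T^n$ lift to the leaves of $\mathcal F$. The resulting holonomy is an action of $\pi_1(\T^n)=\Z^n$ on $\{0\}\times M$ by $C^1$ diffeomorphisms. Its $i$-th generator moves each point for time one along an integral curve of $\mathcal X_i'$. As $\mathcal X_i$ is Lipschitz, Gronwall's inequality shows that this generator is uniformly close to the time-one map of $\mathcal X_i$. We have thus found commuting $C^1$ diffeomorphisms close to $g_1,\dots,g_d,f$. If $\mathcal F$ is close enough to the span of the $\mathcal X_i$, this contradicts Proposition \ref{prop:robust}.

Finally, commuting $C^1$ vector fields which are uniformly close to the $\mathcal X_i$ are pointwise independent, and their orbits form a $C^1$ foliation of the kind just excluded.\qed

\end{document}
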